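\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers \theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rea}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\numberwithin{equation}{section}

\title{On zero-free polynomial approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subseteq\C$ be compact with connected complement. Andersson \cite{A2} conjectured that every function which is continuous on $K$, and holomorphic and zero-free in the interior of $K$, is a uniform limit of polynomials without zeros on $K$. We prove this conjecture. More generally, we show that the polynomials in Mergelyan's theorem can always be chosen so that their zeros in $K$ are isolated interior zeros of the given function. It follows that zeros on the boundary may be admitted in Voronin's universality theorem.
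\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a nonempty compact subset of $\C$ such that $\C\setminus K$ is connected,\footnote{Nothing else is assumed. In particular, $K$ need not be locally connected, its interior may have infinitely many components, and its boundary may have positive area.} and let $K^\circ$ be its interior. We write $\A(K)$ for the algebra of continuous functions on $K$ whose restriction to $K^\circ$ is holomorphic, and $\Vert\cdot\Vert$ for the maximum norm on $K$. A zero of $f\in\A(K)$ will be called {\bf proper} if it lies in $K^\circ$ and is isolated. Our main result reads as follows.

\begin{thm}\label{main}
Let $f\in\A(K)$ and $\varepsilon>0$. Then there is a polynomial $p$ with $\Vert p-f\Vert<\varepsilon$ such that each zero of $p$ in $K$ is a proper zero of $f$, of the same multiplicity.
\end{thm}

By Hurwitz's theorem, a proper zero cannot be removed by a small perturbation. So we obtain

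\begin{cor}\label{conj}
A function $f\in\A(K)$ is a uniform limit of polynomials without zeros on $K$ if and only if it has no proper zeros. In particular, it is such a limit if $f\not=0$ everywhere on $K^\circ$.
\end{cor}

The last assertion was conjectured by Andersson \cite{A2}, and the question was also raised by Gauthier. If $K$ is the closed unit disk, one simply passes from $f(z)$ to $f(rz)$, $r<1$. The difficulty in the general case is that the Riemann maps of the components of $K^\circ$ need not extend to the boundary, so that there is no substitute for this dilation.

We call a polynomial $P$ {\bf adapted} to $f$ if it is monic and each of its zeros is a proper zero of $f$, of the same multiplicity. If $f$ has no proper zeros, this means $P=1$. The proof of Theorem \ref{main} has two parts, and the following lemma is one of them.

\begin{lem}\label{modulus}
Let $f\in\A(K)$ and $\varepsilon>0$. Then there are a polynomial $P$, adapted to $f$, and a function $\varphi$, holomorphic in a neighborhood of $K$, such that $\big\Vert\,\vert Pe^\varphi\vert-\vert f\vert\,\big\Vert<\varepsilon$.
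\end{lem}

The other part is the correction of the argument of $Pe^\varphi$. For this we use an idea of Leiterer \cite[Lemma 1.2]{L}. On a compact bordered Riemann surface he solves $b+ga=e^h$ for given $a\not\equiv0$ and $b$ without common zeros. He takes a logarithm of $b$ only near $\{a=0\}$, on pieces where the values of $b$ lie in disks which miss the origin. Then he obtains a global exponent $h$ from a Cousin splitting which is continuous up to the boundary. In the same way, we take a logarithm of an approximation of $f/(Pe^\varphi)$ only where $\vert f\vert$ is not small, and then we split it. What has to be added is a bound for this logarithm. We get it by showing that the values of the quotient miss a ray (Lemma \ref{ray}). In return, we can say exactly when Leiterer's equation has small solutions in $\A(K)$.

\begin{cor}\label{small}
Let $a,b\in\A(K)$ have no common zeros. Then $b+ga=e^h$ has solutions $g,h\in\A(K)$ with arbitrarily small $\Vert g\Vert$ if and only if $b$ has no proper zeros.
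\end{cor}

The conjecture originates in the universality of the Riemann zeta function \cite{V}, and its equivalence with a universality statement was shown in \cite{A2}. The usual form of Voronin's theorem requires that the target function has no zeros on all of $K$. We now have the following.

\begin{cor}\label{zeta}
Suppose $K$ lies in the strip $\frac12<\rea s<1$, and let $f\in\A(K)$. Then
\begin{equation}\label{univ}
\liminf_{T\to\infty}\frac1T\meas\Big\{t\in[0,T]\;\Big\vert\;\max_{s\in K}\vert\zeta(s+it)-f(s)\vert<\varepsilon\Big\}>0
\end{equation}
holds for all $\varepsilon>0$ if and only if $f$ has no proper zeros.
\end{cor}

Several special cases of the conjecture are known. The case $K^\circ=\emptyset$ is due to Andersson \cite{A1} and, independently, to Gauthier \cite{Gau}, who also treated strictly starlike sets. In \cite{A2} it is proved if $K^\circ$ is a Jordan domain. Chains of Jordan domains were considered by Gauthier and Knese \cite{GK}, and further unions of sets by Andersson and Gauthier \cite{AG}. Khrushchev \cite{Kh} settled the case of locally connected $K$. For arbitrary $K$, Danielyan \cite{D} obtained the approximation for special classes of functions. To our knowledge, the general case has remained open. Approximation of the modulus alone, by rearranging a Green potential, was used by Hjelle and Nicolau \cite{HN} in a different problem, concerning inner functions.

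\section{A criterion for approximation up to an exponential factor}\label{sec2}

We denote by $\D$ the unit disk, by $\T$ the unit circle, and by $\Delta(z,\rho)$ the open disk with center $z$ and radius $\rho$. Area measure is denoted by $dA$, and the area of $U$ by $\vert U\vert$. On $\T$ we use arc length, normalized to total mass $1$. The notation $V\Subset U$ means that $\overline V$ is a compact subset of $U$.

Three classical theorems will be used. They can be found in \cite[Chapters II and VI]{Gam}; for the third see also \cite{RS}.
\begin{itemize}
\item[(M)] (Mergelyan) The polynomials are dense in $\A(K)$.
\item[(W)] (Walsh--Lebesgue) Each real continuous function on $\partial K$ is a uniform limit of harmonic polynomials. Hence, by the maximum principle, it has a unique continuous extension to $K$ which is harmonic in $K^\circ$, and this extension is a uniform limit of harmonic polynomials on $K$.
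\item[(F)] (Farrell--Rubel--Shields) If $\psi$ is holomorphic in $K^\circ$ and $\vert\psi\vert\le c$, then there are polynomials $r_n$ with $\Vert r_n\Vert\le c$ which converge pointwise to $\psi$ on $K^\circ$.
\end{itemize}

Since $\C\setminus K$ is connected, the components of $K^\circ$ are simply connected. For the same reason, we can fix open sets $D_1\supseteq D_2\supseteq\ldots\supseteq K$ such that $\bigcap_n\overline D_n=K$ and each $D_n$ is a finite union of Jordan domains with pairwise disjoint closures. Every real harmonic function on $D_n$ is the real part of a holomorphic function.

A given $f\in\A(K)$ will always be extended to a continuous function on $\C$ with compact support and $\vert f\vert\le\Vert f\Vert$. When $\varepsilon>0$ has been fixed, we put
\begin{equation}\label{Uj}
U_j=\big\{z\in\C\;\big\vert\;\vert f(z)\vert>j\varepsilon\big\},\qquad j=1,2,3,4.
\end{equation}
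These sets are bounded and open, and $U_{j+1}\Subset U_j$.

The first lemma is an application of the length-area method. It is essential that the constant does not depend on $D$.

\begin{lem}\label{ray}
Let $V\Subset U$ be bounded open subsets of $\C$. Then there is a constant $C$ with the following property. Let $D\subseteq\C$ be open, let $\delta>0$, and let $q$ be a zero-free holomorphic function on $D\cap U$ such that
\begin{itemize}
\item[(a)] $\big\vert\log\vert q\vert\big\vert\le\delta$ on $D\cap U$,
\item[(b)] $\vert q(z)\vert\to1$ whenever $z$ tends to a point of $\partial D\cap U$.
\end{itemize}
Then the set $\big\{q(z)/\vert q(z)\vert\;\big\vert\;z\in D\cap V\big\}\subseteq\T$ has measure at most $C\delta$.
\end{lem}

\begin{proof}
Choose an open set $W$ with $V\Subset W\Subset U$, and a real $\chi\in\mathcal C_c^\infty(U)$ with $\chi=1$ on $W$. Put $v=\log\vert q\vert$. For $s>0$, the Lipschitz function $\chi^2\max(v-s,0)$ has compact support in $D\cap U$, by (b). Since $v$ is harmonic, it follows that
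\[
\int_{\{v>s\}}\chi^2\vert\nabla v\vert^2dA=-2\int_{\{v>s\}}\chi\,(v-s)\,\nabla v\cdot\nabla\chi\,dA.
\]
By (a) and the Cauchy--Schwarz inequality, the left hand side is therefore at most $4\delta^2\int\vert\nabla\chi\vert^2dA$. The same holds for $-v$, and $\nabla v=0$ almost everywhere on $\{v=0\}$. Letting $s\to0$ and using the Cauchy--Schwarz inequality once more, we get
\begin{equation}\label{cacc}
\int_{D\cap W}\Big\vert\frac{q'}{q}\Big\vert\,dA=\int_{D\cap W}\vert\nabla v\vert\,dA\le C'\delta,
\end{equation}
where $C'$ depends only on $\chi$ and $W$.

For $\omega\in\T$, let $\Gamma_\omega=\{z\in D\cap U\,\vert\,q(z)=\omega\vert q(z)\vert\}$. We exclude the countably many $\omega$ for which $\Gamma_\omega$ contains a zero of $q'$. Then $\Gamma_\omega$ is a closed one-dimensional submanifold of $D\cap U$, and $v$ is strictly monotone along each of its components. In particular, no component is a closed curve.

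Suppose $\Gamma_\omega$ contains a point of $V$. Starting from this point, follow $\Gamma_\omega$ in a direction in which $\vert v\vert$ increases. This curve leaves every compact subset of $D\cap U$, and, after an initial piece, $\vert v\vert\ge s$ on it for some $s>0$. By (b), the set $\{z\in D\cap\overline W\,\vert\,\vert v(z)\vert\ge s\}$ is compact. Hence the curve leaves $\overline W$, and so the length of $\Gamma_\omega\cap W$ is at least $\dist(V,\C\setminus W)$.

As $\vert\nabla\arg q\vert=\vert q'/q\vert$, the coarea formula shows that the left hand side of \eqref{cacc} equals $2\pi\int_\T\mathrm{length}(\Gamma_\omega\cap W)\,d\omega$. The assertion follows.
\end{proof}

\begin{lem}\label{criterion}
Let $f\in\A(K)$. Let $F_n$, $n=1,2,\ldots$, be functions, each holomorphic in some neighborhood of $K$, such that $\big\Vert\,\vert F_n\vert-\vert f\vert\,\big\Vert\to0$. Then, for each $\varepsilon>0$, there are an index $n$ and a function $h\in\A(K)$ with $\Vert F_ne^h-f\Vert<\varepsilon$.
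\end{lem}

\begin{proof}
It is enough to obtain the bound $15\varepsilon$. We may pass to subsequences, and we may multiply each $F_n$ by the exponential of a function from $\A(K)$. Let $U_j$ be as in \eqref{Uj}.

{\em Normalization of the boundary values.} By (M), there are polynomials $p_n$ with $\Vert p_n-f\Vert\to0$. Replacing $(D_n)$ by a subsequence, we may assume that $F_n$ is holomorphic near $\overline D_n$ and
\begin{equation}\label{conv}
\sup_{D_n}\Big(\vert p_n-f\vert+\big\vert\,\vert F_n\vert-\vert f\vert\,\big\vert\Big)\to0.
\end{equation}
So, for large $n$, the function $\log\vert p_n/F_n\vert$ is continuous on $\overline D_n\cap\overline U_1$, and its maximum modulus there tends to $0$. Let $\chi_0:\C\to[0,1]$ be continuous, equal to $1$ on $U_2$ and to $0$ outside $U_1$. Solving the Dirichlet problem, we find $\varphi_n$, holomorphic in $D_n$, whose real part has the boundary values $\chi_0\log\vert p_n/F_n\vert$. Then $\sup_{D_n}\vert\rea\varphi_n\vert\to0$. We replace $F_n$ by $F_ne^{\varphi_n}$ and put
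\[
q_n=p_n/F_n.
\]
Now \eqref{conv} still holds, and $q_n$ satisfies the hypotheses of Lemma \ref{ray} with $D=D_n$, $U=U_2$ and certain numbers $\delta_n\to0$. We may assume that $\sum\delta_n<\infty$.

{\em The logarithm.} Let $\Omega$ be a component of $K^\circ$ on which $f$ does not vanish identically. Then $\Omega\setminus\{f=0\}$ is connected, and $\vert q_n\vert\to1$ locally uniformly on this set. By Montel's theorem and a diagonal argument, we may assume that, for each such $\Omega$, $q_n$ converges on $\Omega\setminus\{f=0\}$ to a constant $c_\Omega\in\T$.

By Lemma \ref{ray} and the Borel--Cantelli lemma, almost every $\omega\in\T$ is a value of $q_n/\vert q_n\vert$ on $D_n\cap U_3$ for only finitely many $n$. Choose such an $\omega$ different from the countably many $c_\Omega$. After multiplying all $F_n$ by $-\omega$, we may assume that $\omega=-1$. Then, for large $n$, the principal branch gives a holomorphic function
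\[
k_n=\log q_n\quad\text{on }D_n\cap U_3,\qquad\text{with}\quad\vert\rea k_n\vert\le\delta_n,\quad\vert\im k_n\vert<\pi.
\]
Define $\gamma:K^\circ\to\,]-\pi,\pi[$ by $e^{i\gamma}=c_\Omega$ on the components $\Omega$ just considered, and by $\gamma=0$ on the other ones. Then $\gamma$ is locally constant, and $k_n\to i\gamma$ pointwise on $K^\circ\cap U_3$.

Let $\Psi$ be a conformal map from $\D$ onto the rectangle $\{\vert\rea z\vert<1,\ \vert\im z\vert<4\}$. The function $\Psi^{-1}(i\gamma)$ is holomorphic in $K^\circ$, and its modulus is bounded by a constant $c<1$. We apply (F) to it and compose the resulting polynomials with $\Psi$. This gives $\psi_n\in\A(K)$ with
\[
\vert\rea\psi_n\vert<1,\quad\vert\im\psi_n\vert<4\quad\text{on }K,\qquad\psi_n\to i\gamma\quad\text{pointwise on }K^\circ.
\]
So the functions $k_n-\psi_n$ are uniformly bounded on $K\cap U_3$ and tend to $0$ pointwise on $K^\circ\cap U_3$.

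{\em The Cousin splitting} (compare \cite[Corollary 3.2]{L}). Choose $\chi\in\mathcal C_c^\infty(U_3)$ with $0\le\chi\le1$ and $\chi=1$ on $U_4$, and put
\[
w_n(z)=\frac1\pi\int_{K^\circ\cap U_3}\frac{(k_n-\psi_n)(\zeta)}{z-\zeta}\,\frac{\partial\chi}{\partial\overline\zeta}(\zeta)\,dA(\zeta),\qquad z\in\C.
\]
Then $w_n$ is continuous, and $\overline\partial w_n=(k_n-\psi_n)\overline\partial\chi$ on $K^\circ$ in the sense of distributions. By dominated convergence, $k_n-\psi_n\to0$ in $L^3(K^\circ\cap U_3)$. Since $1/z$ is locally in $L^{3/2}$, H\"older's inequality gives $\Vert w_n\Vert\to0$. With $\chi k_n:=0$ outside $U_3$, define
\[
h_n=\chi k_n+(1-\chi)\psi_n-w_n\quad\text{on }K.
\]
This function is continuous, and $\overline\partial h_n=0$ on $K^\circ$. Hence $h_n\in\A(K)$.

On $K\cap U_4$ we have $F_ne^{h_n}=p_ne^{-w_n}$, which tends uniformly to $f$. On $K\setminus U_4$ we have $\vert f\vert\le4\varepsilon$ and $\rea h_n\le1+\delta_n+\Vert w_n\Vert$. As $4e<11$, it follows from \eqref{conv} that $\vert F_ne^{h_n}\vert<11\varepsilon$ on $K\setminus U_4$ for large $n$. Together this gives $\Vert F_ne^{h_n}-f\Vert<15\varepsilon$ for large $n$.
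\end{proof}

\section{Proof of Lemma \ref{modulus}, Theorem \ref{main} and the corollaries}

We keep the notation of Section \ref{sec2} and put $d(z)=\dist(z,\C\setminus K)$. As $n\to\infty$, $\dist(z,\C\setminus D_n)$ decreases to $d(z)$, uniformly on $K$.

For $\xi\in K^\circ$, let $G_\xi$ be the Green function with pole $\xi$ of that component of $K^\circ$ which contains $\xi$, extended by zero to $\C$. So, on this component, $G_\xi=-\log\vert\Phi\vert$, where $\Phi$ is a conformal map onto $\D$ with $\Phi(\xi)=0$. We define $G_{\xi,n}$ in the same way, with $D_n$ in place of $K^\circ$. A nonnegative continuous function which is harmonic where it is positive is subharmonic. In particular, $G_\xi$ and $G_{\xi,n}$ are continuous and subharmonic on $\C\setminus\{\xi\}$.

Lemmas \ref{beurling}, \ref{HL} and \ref{green} are known. The first is the standard consequence of Beurling's projection theorem \cite[Section III.9]{GM}. The second is the subharmonic version of an inequality of Hardy--Littlewood and Fefferman--Stein \cite{FS}, and the third is a case of Carath\'eodory's kernel theorem. We include the short proofs of the last two.

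\begin{lem}\label{beurling}
Let $\Omega\subseteq\C$ be a bounded simply connected domain. Let $w:\Delta(z,\rho)\to[0,M]$ be continuous and subharmonic, and equal to zero outside $\Omega$. Then $w(z)\le2M\sqrt{\dist(z,\C\setminus\Omega)/\rho}$.
\end{lem}

\begin{lem}\label{HL}
Let $W\Subset U$ be bounded open subsets of $\C$. Then there is a constant $C_0$ such that each continuous subharmonic function $w\ge0$ on $U$ satisfies
\[
\sup_Ww\le C_0\Big(\int_Uw^{1/3}dA\Big)^3.
\]
\end{lem}

\begin{proof}
After shrinking $U$, independently of $w$, we may assume that $w$ is bounded. Put $r(z)=\dist(z,\partial U)$ and $N=\sup_Ur^6w$. On the disk $\Delta(z,r(z)/2)$ we have $w\le2^6Nr(z)^{-6}$. Hence the mean value inequality for this disk gives
\[
w(z)\le\frac{4}{\pi r(z)^2}\cdot\frac{16N^{2/3}}{r(z)^4}\int_Uw^{1/3}dA.
\]
Thus $N^{1/3}\le\frac{64}{\pi}\int_Uw^{1/3}dA$, and $r$ has a positive lower bound on $W$.
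\end{proof}

\begin{lem}\label{green}
For each $\xi\in K^\circ$, $G_{\xi,n}$ decreases to $G_\xi$, uniformly on the compact subsets of $\C\setminus\{\xi\}$.
\end{lem}

\begin{proof}
The functions $G_{\xi,n}-G_\xi$ are nonnegative, harmonic in $K^\circ$, and decreasing in $n$. Their limit $w$ is harmonic in $K^\circ$ and zero outside $K$. Let $\rho=d(\xi)/3$, and let $M$ be a bound for $G_{\xi,1}$ outside $\Delta(\xi,\rho)$. If $d(z)<\rho$, then Lemma \ref{beurling}, applied to $G_{\xi,n}$, gives in the limit $w(z)\le2M\sqrt{d(z)/\rho}$. So $w=0$ on $\partial K$ and, by the maximum principle, also on $K^\circ$. The uniformity follows from Dini's theorem.
\end{proof}

The main step towards Lemma \ref{modulus} is to move the pole of a Green function out of $K$. Since we will have to sum over many poles, the error must be small compared with the Green function itself.

\begin{lem}\label{pole}
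Let $V\Subset U$ be bounded open subsets of $\C$, let $Z$ be a compact set with $Z\cap\overline U=\emptyset$, and let $\tau>0$. Then there is $\eta_0>0$ with the following property. For each $\xi\in K^\circ\cap Z$ with $d(\xi)<\eta_0$ and each $\sigma>0$, there is a nonnegative harmonic function $t$ in a neighborhood of $K$ such that
\begin{equation}\label{poleest}
\vert t-G_\xi\vert\le\tau\int_UG_\xi\,dA+\sigma\quad\text{on }K\cap\overline V.
\end{equation}
\end{lem}

\begin{proof}
{\em Choice of $\eta_0$.} We may assume that $V\not=\emptyset$. Fix an open set $W$ with $V\Subset W\Subset U$, and $\rho>0$ such that $\Delta(z,\rho)\subseteq W$ for $z\in\overline V$ and $\Delta(z,\rho)\cap\overline U=\emptyset$ for $z\in Z$. Let $C_0$ be the constant from Lemma \ref{HL}, and put
\[
c_0=\sup_{y\in\D}\int_\T\frac{d\alpha}{\vert\alpha-y\vert^{2/3}},\qquad C_1=C_0\vert U\vert^2,\qquad C_2=4(8c_0)^3C_1.
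\]
Note that $1\le c_0<\infty$. By H\"older's inequality, each $w$ as in Lemma \ref{HL} satisfies
\begin{equation}\label{holder}
\sup_Ww\le C_0\Big(\int_Uw^{1/3}dA\Big)^3\le C_1\int_Uw\,dA.
\end{equation}
Choose $\eta>0$ with
\begin{equation}\label{eta}
2C_2\sqrt{2\eta/\rho}\le\tau.
\end{equation}
The set $Q=\{z\in K\cap\overline V\,\vert\,d(z)\ge\eta\}$ is a compact subset of $K^\circ$. So it meets only finitely many components $\Omega_1,\ldots,\Omega_r$ of $K^\circ$, and the sets $Q_k=Q\cap\Omega_k$ are compact. Fix points $z_k\in Q_k$ and conformal maps $\beta_k$ from $\Omega_k$ onto $\D$ with $\beta_k(z_k)=0$. Choose $0<R<1$ such that $\vert\beta_k\vert\le R$ on $Q_k$ for all $k$.

Next choose $0<\kappa<1/4$ so small that
\begin{equation}\label{kappa}
\left\vert\frac{\vert\alpha-x\vert^2}{\vert\alpha-y\vert^2}\cdot\frac{1-\vert y\vert^2}{-2\log\vert y\vert}-1\right\vert\le\frac{\tau}{C_1}
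\end{equation}
for all $\alpha\in\T$ and $x,y\in\D$ with $\vert\alpha-x\vert\ge1$, $1-\vert x\vert\le\kappa$ and $\vert x-y\vert\le\kappa$. If $\xi\in\Omega_k$, then $G_\xi(z_k)=-\log\vert\beta_k(\xi)\vert$, which tends to $0$ with $d(\xi)$. Hence we can choose $\eta_0>0$ such that $2\sqrt{\eta_0/\rho}\le1/8$ and
\begin{equation}\label{eta0}
2G_\xi(z_k)<\kappa(1-R)\quad\text{whenever }\xi\in\Omega_k,\ d(\xi)<\eta_0,\ 1\le k\le r.
\end{equation}

Now let $\xi\in K^\circ\cap Z$ with $d(\xi)<\eta_0$ be given, and put
\[
m=\int_UG_\xi\,dA,\qquad m_n=\int_UG_{\xi,n}\,dA.
\]
By Lemma \ref{green}, $m_n$ decreases to $m$. By \eqref{holder}, $G_\xi\le C_1m$ on $W$. So Lemma \ref{beurling} and \eqref{eta} give
\begin{equation}\label{thinG}
0\le G_\xi\le\tau m\quad\text{on }(K\cap\overline V)\setminus Q.
\end{equation}
If $\xi$ lies in none of the $\Omega_k$, then $G_\xi=0$ on $Q$, and we can take $t=0$. Therefore let $\xi\in\Omega_i$. From now on, $n$ is always sufficiently large, depending on $\xi$.

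{\em Construction of $t$.} Let $D_n'$ be the component of $D_n$ which contains $\xi$, and let $\Phi_n$ be a conformal map from $D'_n$ onto $\D$ with $\Phi_n(\xi)=0$. Since $D'_n$ is a Jordan domain, $\Phi_n$ extends to a homeomorphism of the closures. Put $x_n=\Phi_n(z_i)$. For $\alpha\in\T$, define
\[
v_\alpha=\frac{1-\vert\Phi_n\vert^2}{\vert\alpha-\Phi_n\vert^2}\quad\text{on }D'_n,\qquad v_\alpha=0\quad\text{on }\C\setminus D'_n.
\]
This function is nonnegative and harmonic in $D_n$. As $1-s^2\le-2\log s$ for $0<s\le1$,
\begin{equation}\label{average}
\int_\T v_\alpha(z)^{1/3}d\alpha\le c_0\big(2G_{\xi,n}(z)\big)^{1/3}\quad\text{for all }z\in\C.
\end{equation}

{\bf Statement 1.} There is $\alpha\in\T$ such that
\begin{itemize}
\item[(a)] $\Phi_n^{-1}(\alpha)\notin U$,
\item[(b)] $\int_Uv_\alpha^{1/3}dA\le8c_0\int_U(2G_{\xi,n})^{1/3}dA$,
\item[(c)] $v_\alpha(z_k)^{1/3}\le8rc_0\big(2G_{\xi,n}(z_k)\big)^{1/3}$ for $k=1,\ldots,r$,
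\item[(d)] $\vert\alpha-x_n\vert\ge1$.
\end{itemize}

{\em Proof of Statement 1.} Let $w(z)$ be the harmonic measure of $\partial D'_n\cap U$ with respect to $D'_n$ at the point $z$, and let $w=0$ outside $D'_n$. The set of $\alpha$ for which (a) fails has measure $w(\xi)$. On $\Delta(\xi,\rho)$, $w$ is continuous and subharmonic, and $0\le w\le1$. Moreover $\dist(\xi,\C\setminus D_n')<\eta_0$. So $w(\xi)\le1/8$, by Lemma \ref{beurling}. By \eqref{average} and Chebyshev's inequality, each of (b) and (c) fails on a set of measure at most $1/8$. Finally, (d) holds whenever $\rea(\overline\alpha x_n)\le0$, so it fails on a set of measure at most $1/2$. These four bounds add up to $7/8$, which proves Statement 1.

With such an $\alpha$, we put
\[
t_n=\tfrac12\vert\alpha-x_n\vert^2v_\alpha.
\]
Then $0\le t_n\le2v_\alpha$, and $t_n$ is harmonic in the neighborhood $D_n$ of $K$.

{\bf Statement 2.} $\limsup_{n\to\infty}\max_{K\cap\overline V}\vert t_n-G_\xi\vert\le\tau m$.

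{\em Proof of Statement 2.} We consider three parts of $K\cap\overline V$.

First let $z\in(K\cap\overline V)\setminus Q$. By (a), $v_\alpha$ is continuous and subharmonic on $U$. Lemma \ref{HL}, condition (b) and the second inequality in \eqref{holder} give
\[
\sup_Wt_n\le2C_0(8c_0)^3\Big(\int_U(2G_{\xi,n})^{1/3}dA\Big)^3\le C_2m_n.
\]
For large $n$, independently of $z$, we have $\dist(z,\C\setminus D'_n)<2\eta$. So $0\le t_n(z)\le\tau m_n$, by Lemma \ref{beurling} and \eqref{eta}. Together with \eqref{thinG}, this shows that $\vert t_n(z)-G_\xi(z)\vert\le\tau m_n$.

Next consider $Q_k$ with $k\not=i$. Here $G_\xi=0$. By Lemma \ref{green} and (c), $t_n(z_k)\to0$. By Harnack's inequality in $\Omega_k$, then $t_n\to0$ uniformly on $Q_k$.

Finally let $z\in Q_i$, and write $x=x_n$, $y=\Phi_n(z)$. By \eqref{eta0} and Lemma \ref{green},
\[
1-\vert x\vert\le1-\vert x\vert^2\le2G_{\xi,n}(z_i)<\kappa(1-R).
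\]
The Schwarz lemma, applied to $\Phi_n\circ\beta_i^{-1}$, gives
\[
\vert x-y\vert\le R\vert1-\overline xy\vert\le R(1-\vert x\vert^2)+R\vert x-y\vert,
\]
and hence $\vert x-y\vert\le\kappa$. By (d), we can therefore apply \eqref{kappa}, which says that $\vert t_n(z)/G_{\xi,n}(z)-1\vert\le\tau/C_1$. Since $G_{\xi,n}(z)\le C_1m_n$ by \eqref{holder}, we get $\vert t_n(z)-G_{\xi,n}(z)\vert\le\tau m_n$. As $G_{\xi,n}\to G_\xi$ uniformly on $Q_i$ and $m_n\to m$, Statement 2 follows.

By Statement 2, $t=t_n$ satisfies \eqref{poleest} if $n$ is large enough.
\end{proof}

{\bf Proof of Lemma \ref{modulus}.} We may assume that $\Vert f\Vert\le1$ and $\varepsilon<1$, and it is enough to obtain the bound $4\varepsilon$. Let $U_j$ be as in \eqref{Uj}. Put $L=\log(1/\varepsilon)$, and choose $\delta>0$ and $\tau>0$ with
\[
e^{4\delta}\le1+\varepsilon,\qquad\tau\vert U_1\vert(L+1)\le\delta.
\]
Let $\eta_0$ be the number given by Lemma \ref{pole} for this $\tau$ and
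\[
V=U_2,\qquad U=U_1,\qquad Z=\big\{z\in K\;\big\vert\;\vert f(z)\vert\le\varepsilon/2\big\}.
\]

{\em The polynomial $P$.} Let $Y$ be the set of all $z\in K^\circ$ such that $d(z)\ge\eta_0$ and $f$ does not vanish identically on the component of $K^\circ$ containing $z$. Then $Y$ is compact and contains only finitely many zeros of $f$, all of them proper. Let $\lambda_1,\ldots,\lambda_\ell$ be these zeros, repeated according to multiplicity, and put
\[
P(z)=\prod_{j=1}^\ell(z-\lambda_j),\qquad S=\sum_{j=1}^\ell G_{\lambda_j},\qquad u=\log\vert f\vert+S\quad\text{on }K.
\]
Then $P$ is adapted to $f$. After removing the singularities at the $\lambda_j$, the function $\log\vert P\vert+S$ is continuous on $K$ and harmonic in $K^\circ$. Likewise, $u$ is a continuous map from $K$ to $[-\infty,\infty[$, which is finite on $Y$ and harmonic on $K^\circ\cap\{u>-\infty\}$. We have $u\ge\log\vert f\vert$, with equality on $\partial K$. By the maximum principle, $u\le0$.

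{\em A Green potential.} Choose $M>\log(2/\varepsilon)$ so large that $u>-M$ on $Y$. The function $u_M=\max(u,-M)$ is continuous on $K$ and subharmonic in $K^\circ$. Its Riesz measure $\mu=\frac1{2\pi}\Delta u_M$ on $K^\circ$ is supported in the set
\[
\Sigma=\big\{\xi\in K^\circ\;\big\vert\;u(\xi)=-M\big\}.
\]
Each $\xi\in\Sigma$ lies in $Z$, because $\log\vert f\vert\le u$. It also satisfies $d(\xi)<\eta_0$, because $u>-M$ on $Y$, and $u=-\infty$ on the components where $f$ vanishes identically. So Lemma \ref{pole} applies to all points of $\Sigma$.

By (W), there is a continuous function $H$ on $K$ which is harmonic in $K^\circ$ and equal to $u_M$ on $\partial K$. Put $G=H-u_M$ on $K$ and $G=0$ outside $K$. Then $G$ is continuous on $\C$, superharmonic in $K^\circ$, and zero on $\partial K$. The Riesz decomposition on each component of $K^\circ$ gives
\[
G(z)=\int_\Sigma G_\xi(z)\,d\mu(\xi),\qquad z\in\C.
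\]
On $K\cap\overline U_1$ we have $u\ge\log\vert f\vert\ge-L>-M$. Since $H\le0$, it follows that
\begin{equation}\label{GL}
u_M=u\quad\text{on }K\cap\overline U_1,\qquad0\le G\le L\quad\text{on }\overline U_1.
\end{equation}

The sets $\Sigma_k=\{\xi\in\Sigma\,\vert\,d(\xi)\ge1/k\}$ are compact, and $G_\xi(z)$ is a continuous function of $(\xi,z)\in\Sigma_k\times\overline U_1$. By monotone convergence and Dini's theorem, $\int_{\Sigma_k}G_\xi\,d\mu(\xi)\to G$ uniformly on $\overline U_1$. Approximating one of these integrals by a Riemann sum, we find finitely many points $\xi_j\in\Sigma$ and numbers $c_j>0$ such that
\begin{equation}\label{sum}
\Big\vert G-\sum_jc_jG_{\xi_j}\Big\vert\le\delta\quad\text{on }\overline U_1.
\end{equation}

{\em Removing the poles.} Choose $\sigma>0$ with $\sigma\sum_jc_j\le\delta$. Let $t_j$ be the function given by Lemma \ref{pole} for $\xi_j$ and $\sigma$, and put $T=\sum_jc_jt_j$. Then $T$ is nonnegative and harmonic in a neighborhood of $K$. By \eqref{GL} and \eqref{sum}, and as $\delta<1$,
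\[
\sum_jc_j\int_{U_1}G_{\xi_j}\,dA\le\vert U_1\vert(L+1).
\]
So, summing the estimates \eqref{poleest} and using \eqref{sum} again, we obtain
\begin{equation}\label{TG}
\vert T-G\vert\le3\delta\quad\text{on }K\cap\overline U_2.
\end{equation}

By (W), there is a harmonic polynomial $v$ with
\begin{equation}\label{v}
\big\vert v-\big(H-\log\vert P\vert-S\big)\big\vert\le\delta\quad\text{on }K.
\end{equation}
The function $v-T$ is harmonic in some $D_n$. Hence $v-T=\rea\varphi$, where $\varphi$ is holomorphic in $D_n$. Put $F=Pe^\varphi$. On $K\cap\overline U_2$ we have $H-S-G=u-S=\log\vert f\vert$, by \eqref{GL}. So \eqref{TG} and \eqref{v} give
\begin{equation}\label{big}
\big\vert\log\vert F\vert-\log\vert f\vert\big\vert\le4\delta\quad\text{on }K\cap\overline U_2.
\end{equation}
In particular, $\big\vert\,\vert F\vert-\vert f\vert\,\big\vert\le e^{4\delta}-1\le\varepsilon$ on $K\cap\overline U_2$.

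It remains to consider $K\setminus\overline U_2$, where $\vert f\vert\le2\varepsilon$. Since $T\ge0$, and $S=0$ and $H=u_M$ on $\partial K$, it follows from \eqref{v} that
\[
\log\vert F\vert\le u_M+\delta\le\log(2\varepsilon)+\delta\quad\text{on }\partial K\setminus U_2.
\]
On $K\cap\partial U_2$ we have $\vert f\vert=2\varepsilon$, and therefore $\log\vert F\vert\le\log(2\varepsilon)+4\delta$, by \eqref{big}. These two sets cover the boundary of $K^\circ\setminus\overline U_2$. By the maximum principle, $\vert F\vert\le2\varepsilon e^{4\delta}<4\varepsilon$ on all of $K\setminus\overline U_2$. Hence $\big\Vert\,\vert F\vert-\vert f\vert\,\big\Vert<4\varepsilon$. \qed

\medskip
{\bf Proof of Theorem \ref{main}.} By Lemma \ref{modulus}, there are polynomials $P_n$, adapted to $f$, and functions $\varphi_n$, holomorphic near $K$, such that $\vert P_ne^{\varphi_n}\vert\to\vert f\vert$ uniformly on $K$. Lemma \ref{criterion}, with $F_n=P_ne^{\varphi_n}$, now gives an adapted polynomial $P$ and a function $h\in\A(K)$ with
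\begin{equation}\label{Peh}
\Vert Pe^h-f\Vert<\varepsilon.
\end{equation}
By (M), we can choose a polynomial $r$ so close to $e^h$ that $r$ has no zeros on $K$ and $\Vert Pr-f\Vert<\varepsilon$. Then $p=Pr$ is as required. \qed

\medskip
{\bf Proof of Corollary \ref{small}.} The condition is necessary by Hurwitz's theorem. Conversely, suppose $b$ has no proper zeros. By (M) and the polynomial convexity of $K$, the maximal ideal space of $\A(K)$ is $K$. So $xa+yb=1$ for some $x,y\in\A(K)$. By \eqref{Peh}, where now $P=1$, there is $h_0\in\A(K)$ such that $r=e^{h_0}-b$ has arbitrarily small norm. We have $e^{h_0}=(1+ry)b+rxa$. If $\Vert ry\Vert<1$, then
\[
g=\frac{rx}{1+ry},\qquad h=h_0-\log(1+ry)
\]
solve the equation, and $\Vert g\Vert\to0$ as $\Vert r\Vert\to0$. \qed

\medskip
{\bf Proof of Corollary \ref{zeta}.} The universality theorem (see \cite{V} and \cite[Chapter 1]{St}) states that \eqref{univ} holds for all $\varepsilon>0$ if $f$ has no zeros on $K$. If $f$ has no proper zeros, we apply it, with $\varepsilon/2$, to a polynomial $p$ without zeros on $K$ such that $\Vert p-f\Vert<\varepsilon/2$.

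The converse is the usual argument. Let $s_0$ be a proper zero of $f$. Choose $\rho>0$ such that $\Delta(s_0,\rho)\Subset K^\circ$ and $\varepsilon:=\min_{\vert s-s_0\vert=\rho}\vert f(s)\vert>0$. For each $t$ in the set in \eqref{univ}, $\zeta$ has a zero in $\Delta(s_0+it,\rho)$, by Rouch\'e's theorem. One zero accounts for a set of $t$ of measure at most $2\rho$. By the Bohr--Landau theorem \cite[Chapter IX]{T}, for each $\sigma_0>\frac12$ there are only $o(T)$ zeros with $\rea s\ge\sigma_0$ and $\vert\im s\vert\le T$. Taking $\sigma_0=\rea s_0-\rho$, we see that the set in \eqref{univ} has measure $o(T)$. \qed

\begin{thebibliography}{99}

\bibitem{A1} J. Andersson, {\em Lavrent'ev's approximation theorem with nonvanishing polynomials and universality of zeta-functions}, in: New directions in value-distribution theory of zeta and $L$-functions, Shaker, Aachen, 7--10 (2009).

\bibitem{A2} J. Andersson, {\em Mergelyan's approximation theorem with nonvanishing polynomials and universality of zeta-functions}, J. Approx. Theory {\bf 167}, 201--210 (2013).

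\bibitem{AG} J. Andersson and P. M. Gauthier, {\em Mergelyan's theorem with polynomials non-vanishing on unions of sets}, Complex Var. Elliptic Equ. {\bf 59}, 99--109 (2014).

\bibitem{D} A. A. Danielyan, {\em On the zero-free polynomial approximation problem}, J. Approx. Theory {\bf 205}, 60--63 (2016).

\bibitem{FS} C. Fefferman and E. M. Stein, {\em $H^p$ spaces of several variables}, Acta Math. {\bf 129}, 137--193 (1972).

\bibitem{Gam} T. W. Gamelin, {\em Uniform algebras}, Prentice-Hall, 1969.

\bibitem{GM} J. B. Garnett and D. E. Marshall, {\em Harmonic measure}, Cambridge University Press, 2005.

\bibitem{Gau} P. M. Gauthier, {\em Approximation of and by the Riemann zeta-function}, Comput. Methods Funct. Theory {\bf 10}, 603--638 (2010).

\bibitem{GK} P. M. Gauthier and G. Knese, {\em Zero-free polynomial approximation on a chain of Jordan domains}, Ann. Sci. Math. Qu\'ebec {\bf 36}, 107--112 (2012).

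\bibitem{HN} G. A. Hjelle and A. Nicolau, {\em Approximating the modulus of an inner function}, Pacific J. Math. {\bf 228}, 103--118 (2006).

\bibitem{Kh} S. Khrushchev, {\em Mergelyan's theorem for zero free functions}, J. Approx. Theory {\bf 169}, 1--6 (2013).

\bibitem{L} J. Leiterer, {\em On holomorphic matrices on bordered Riemann surfaces}, arXiv preprint, October 2020.

\bibitem{RS} L. A. Rubel and A. L. Shields, {\em Bounded approximation by polynomials}, Acta Math. {\bf 112}, 145--162 (1964).

\bibitem{St} J. Steuding, {\em Value-distribution of $L$-functions}, Lecture Notes in Math. 1877, Springer, 2007.

\bibitem{T} E. C. Titchmarsh, {\em The theory of the Riemann zeta-function}, 2nd edn., Oxford University Press, 1986.

\bibitem{V} S. M. Voronin, {\em Theorem on the ``universality'' of the Riemann zeta-function}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 39}, 475--486 (1975).

\end{thebibliography}
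\end{document}
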